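# Almost maximal volume implies almost isometry under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed $n$-manifold with $\mathrm{Ric}\ge n-1$ and volume $(1-\delta)\mathrm{Vol}(S^n)$, with $\delta$ small, is $(1+C_n\delta)$-bi-Lipschitz diffeomorphic to the round sphere. The linear rate is optimal. Almost Euclidean balls in noncollapsed RCD spaces have $(1+\varepsilon)$-bi-Lipschitz charts. Under a lower Ricci bound, noncollapsed Gromov–Hausdorff convergence to a smooth closed manifold is $C^0$ convergence of the metrics, up to diffeomorphisms. The maps come from the flow of an explicit vector field built from the heat kernel.

## 1. Introduction

Throughout, $n\ge2$, and every $\mathrm{RCD}(K,n)$ space $(X,d,m)$ is noncollapsed, meaning $m=\mathcal H^n$. Complete Riemannian $n$-manifolds with $\mathrm{Ric}\ge K$ and their noncollapsed limits are examples. The density at $x$ is $\Theta(x)=\lim_{r\to0}m(B_r(x))/\omega_nr^n$.

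A map $F$ has *distortion at most $L$* if, for the ambient distances,
$$e^{-L}d(x,y)\le d(Fx,Fy)\le e^{L}d(x,y)\quad\text{for all }x,y.$$
A *chart* is a homeomorphism onto an open subset of $\mathbb R^n$.

### Previous results

Colding [Co] proved that $\mathrm{Ric}\ge n-1$ and almost maximal volume imply Gromov–Hausdorff closeness to $S^n$; see Aubry [Au] for quantitative versions. Cheeger and Colding [CC] obtained a diffeomorphism, bi-Hölder stability, and bi-Hölder charts near almost regular points. They asked whether bi-Hölder can be replaced by bi-Lipschitz [CC, Remark 5.15].

Canonical maps satisfying
$$(1-\varepsilon)d(x,y)^{1+\varepsilon}\le d(Fx,Fy)\le(1+\varepsilon)d(x,y)$$
were found by Cheeger–Jiang–Naber [CJN] for balls and by Wang–Zhao [WZ] for spheres. Honda–Peng [HP] obtained this estimate for RCD spaces near closed manifolds. Wang and Zhao also showed that their eigenfunction map is not uniformly bi-Lipschitz.

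The strongest local result I know is in a September 2026 preprint of OpenAI [OA]. It shows that every point with $\Theta=1$ has some neighbourhood with an $L_n$-bi-Lipschitz chart, for a dimensional constant $L_n$. That theorem gives neither a constant close to $1$ nor a global map. Almost isometries are known under lower *sectional* curvature bounds [BGP, JL].

### New results

Below, $\delta_n$ and $C_n$ are positive dimensional constants.

**Theorem A.** Let $M$ be an $\mathrm{RCD}(n-1,n)$ space with $\mathcal H^n(M)=(1-\delta)\mathcal H^n(S^n)$ and $\delta\le\delta_n$. There is a homeomorphism $M\to S^n$ of distortion at most $C_n\delta$, canonically determined by $M$ up to $O(n+1)$. If $M$ is a smooth closed manifold, there is also a diffeomorphism of distortion at most $C_n\delta$.

Comparing volumes shows that every homeomorphism $M\to S^n$ has distortion at least $\delta/n$. So the Lipschitz distance to the sphere is comparable to the volume deficit for every such $M$.

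It follows that $d_{GH}(M,S^n)\le C_n\delta$. For smooth $M$, [Do] then shows that the eigenvalues of the Hodge Laplacian agree with those of $S^n$ up to a factor $e^{C_n\delta}$, in every degree and uniformly in the index.

**Theorem B.** An $\mathrm{RCD}(0,n)$ space with asymptotic volume ratio $1-\delta$, $\delta\le\delta_n$, admits a homeomorphism onto $\mathbb R^n$ of distortion at most $C_n\delta$.

**Theorem C.** Let $\varepsilon>0$.

1. There is $\delta=\delta(n,\varepsilon)>0$ such that, if $X$ is $\mathrm{RCD}(-\delta,n)$ and $m(B_4(o))\ge(1-\delta)\omega_n4^n$, then $B_1(o)$ has a chart of distortion at most $\varepsilon$.
2. In any $\mathrm{RCD}(K,n)$ space, every point $o$ with $\Theta(o)\ge1-\delta_n$ has a neighbourhood with a chart of distortion at most $C_n(1-\Theta(o))+\varepsilon$.

**Theorem D.** For each $\varepsilon>0$ there is $\delta=\delta(n,\varepsilon)>0$ with the following property. Let $X,Y$ be $\mathrm{RCD}(-\delta,n)$ spaces, and suppose all unit balls of $Y$ have volume at least $(1-\delta)\omega_n$. Then every $\delta$-Gromov–Hausdorff approximation $X\to Y$ is uniformly $\varepsilon$-close to a homeomorphism of distortion at most $\varepsilon$.

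Moreover, suppose closed $n$-manifolds $(M_j,g_j)$ with $\mathrm{Ric}\ge K$ converge to a closed Riemannian $n$-manifold $(Y,g)$. Then there are diffeomorphisms $\phi_j:Y\to M_j$, for large $j$, with $\phi_j^*g_j\to g$ in $C^0$.

The thresholds come from compactness arguments and are not explicit.

### Method

We start with bi-Hölder coordinates $u$. Their covariance matrix $G(x,t)$ under the heat kernel defines a metric $g_t=2tG^{-1}$, which describes $X$ at scale $\sqrt t$. These metrics can blow up as $t\to0$.

Let $V$ be the covariance of $u$ with the Harnack expression of Perelman and Ni [Pe, Ni]. An exact identity, (6.1), shows that the flow of $V/2t$ cancels the change of $g_t$. The errors are linear in the derivative of a monotone entropy, so they can be summed over all scales.

Correcting degenerate coordinates in the space of their values is also the plan of [OA], which uses a different, discrete iteration. Section 3 is a parabolic version of the transformation theorems in [CJN, WZ]. Lemma 5.2 is related to Poon's frequency formula [Po] and to the sharp cone splitting of [CJN]. The metric $g_t$ is close to the heat kernel Fisher metric studied in [CK, Ge]. The gluing and smoothing in Section 9 follow ideas of Tukia–Väisälä [TV] and Karcher [Ka].

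## 2. Background

Let $X$ be $\mathrm{RCD}(-\kappa,n)$ with $\kappa\ge0$, heat semigroup $P_t$ and heat kernel $p_t$. We use the following facts.

**(R1) Volume** [CC, DG, KM]. Bishop–Gromov comparison holds and $\Theta\le1$. Points with $\Theta=1$ are dense and have Euclidean tangent cones. Volume is continuous under pointed Gromov–Hausdorff convergence. Tangent cones are metric cones. When $\kappa=0$ and the asymptotic volume ratio is positive, blow-downs are metric cones, and ratio $1$ forces $X=\mathbb R^n$. If $\kappa r^2$ is small and $B_{2r}(x)$ has almost Euclidean volume, then $B_r(x)$ is Gromov–Hausdorff close to a Euclidean ball and $x$ has a manifold neighbourhood.

**(R2) Gaussian bounds** [JLZ, Theorem 1.2 and Corollary 1.2; Da, Theorem 4]. For $\kappa t\le1$, $\beta>0$ and $k\ge0$, with $C=C(n,k,\beta)$ and $d=d(x,y)$,
$$p_t(x,y)\ge\frac{e^{-(1+\beta)d^2/4t}}{C\,m(B_{\sqrt t}(x))},\qquad
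t^k|\partial_t^kp_t|+t^{k+\frac12}|\nabla_y\partial_t^kp_t|\le\frac{Ce^{-(1-\beta)d^2/4t}}{m(B_{\sqrt t}(x))}.$$
The mixed derivative bound follows from the others by the semigroup law. By volume comparison, changing the centre of the ball from $x$ to $y$ costs at most a factor $Ce^{\beta d^2/t}$.

**(R3) Li–Yau inequality** [Ji, Theorem 1.2]. For $\kappa t\le1$,
$$t|\nabla\log p_t|^2\le e^{2\kappa t/3}\,t\Delta p_t/p_t+n/2+C\kappa t .$$

**(R4) Bakry–Émery inequalities** [Sa, BGL]. We have $|\nabla P_t\varphi|\le e^{\kappa t}P_t|\nabla\varphi|$. Consequently $\nu=p_t(x,\cdot)m$ satisfies
$$\mathrm{Var}_\nu\varphi\le2te^{2\kappa t}\!\int|\nabla\varphi|^2d\nu,\qquad \mathrm{Ent}_\nu\varphi^2\le4te^{2\kappa t}\!\int|\nabla\varphi|^2d\nu.$$

**(R5) Hessians** [Gi, Ha, DG], localized with the cutoffs of [MN]. A locally Lipschitz $\varphi$ with $\Delta\varphi\in W^{1,2}_{loc}$ has a Hessian in $L^2_{loc}$ with trace $\Delta\varphi$. The usual product rules hold, and weakly
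$$\tfrac12\Delta|\nabla\varphi|^2\ge|\nabla^2\varphi|^2+\langle\nabla\varphi,\nabla\Delta\varphi\rangle-\kappa|\nabla\varphi|^2 .$$
Compactly supported functions of this kind are dense in $W^{1,2}$.

**(R6) Convergence** [AH, AHT, GMS]. Along convergent sequences of spaces, heat kernels converge locally uniformly. By (R2), so do their time derivatives. Rellich compactness and lower semicontinuity of energy hold on balls. For compact spaces, eigenvalues converge, and eigenfunctions converge uniformly along subsequences.

Call a function *tame* if it is $O(e^{\beta d(o,\cdot)^2})$ for every $\beta>0$. A *backward solution* on $[0,T]$ is $\varphi_t=P_{T-t}\varphi_T$, with $\varphi_T$ continuous and tame.

For a base point $x$ and a time $t$, write
$$p=p_t(x,\cdot),\quad f=-\log p,\quad \rho=\frac{d(x,\cdot)}{\sqrt t},\quad E\varphi=E_t\varphi=\int\varphi\,p\,dm,\quad L^2_t=L^2(p\,m).$$
The operators $\nabla$ and $\Delta$ act on the integration variable. Thus $\partial_tf=\Delta f-|\nabla f|^2$. With $D_t=\partial_t+\nabla f\cdot\nabla$, integration by parts gives
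$$\frac d{dt}E\chi=E[D_t\chi],\qquad E[\chi D_t\varphi]=E\langle\nabla\chi,\nabla\varphi\rangle\ \text{ for backward solutions }\varphi.\tag{2.1}$$

By (R2), $f$ and backward solutions are tame at interior times, as are their time derivatives and the gradients of these. By (R5), the $L^2(B_R)$ norms of their Hessians grow tamely in $R$. Every integral below carries a positive power of $p$. Cutoff arguments therefore justify our integrations by parts and time differentiations.

Unless indicated otherwise, $C$ depends only on $n$. We fix $\eta=1/100$.

## 3. Preliminary coordinates

For $0<\sigma<1/2$, call $x$ *$\sigma$-flat* if $\kappa\le\sigma^2$ and $m(B_r(x))\ge(1-\sigma)\omega_nr^n$ for all $r\le1/\sigma$. Spaces pointed at $\sigma_j$-flat points converge to $\mathbb R^n$ when $\sigma_j\to0$.

**Lemma 3.1.** Let $\varphi$ be a backward solution on $[0,t]$ with $\kappa t\le1$. Let $0\le r\le\lambda t$ with $\lambda<1$. Then
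$$t^k|\partial_r^k\varphi_r|(y)+t^{k+\frac12}|\nabla\partial_r^k\varphi_r|(y)\le C(n,k,\lambda,\beta)\,\|\varphi_t\|_{L^2_t}\exp\frac{(1+\beta)d(x,y)^2}{4(t+r)}.$$

*Proof.* By Cauchy–Schwarz,
$$|\varphi_r(y)|^2\le\|\varphi_t\|^2_{L^2_t}\int \frac{p_{t-r}(y,z)^2}{p_t(x,z)}\,dm(z).$$
Insert (R2) and the inequality
$$\frac{d(x,z)^2}{4t}\le\frac{d(y,z)^2}{2(t-r)}+\frac{d(x,y)^2}{2(t+r)},$$
perturbing the coefficients slightly to leave an integrable Gaussian in $z$. The derivatives are estimated in the same way. ∎

Let $\Omega=B_{1/2}(o)$, and let $u$ be an $\mathbb R^n$-valued backward solution on $[0,1/\sigma]$. Put
$$a=a_t=u_t-u_0(x),\qquad G(x,t)=E[aa^T].$$
Note that $Ea=0$. Call $u$ *$\sigma$-admissible* if every $x\in\Omega$ is $\sigma$-flat and
$$0<G(x,t)\le2^{1+\sigma}G(x,t/2)\qquad(x\in\Omega,\ 0<t\le1/\sigma).\tag{3.1}$$

**Lemma 3.2.** Fix $\sigma$, and let $o_j\in X_j$ be $\sigma_j$-flat with $\sigma_j\to0$. Suppose the terminal values $u^j_{1/\sigma}$ have uniform polynomial growth and converge locally uniformly to the identity of $\mathbb R^n$. Then $u^j$ is $\sigma$-admissible for large $j$.

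In particular, every sufficiently flat point is the centre of a $\sigma$-admissible solution.

*Proof.* By (R1), all points of $\Omega_j$ become arbitrarily flat. Also $G_j\to2tI$ uniformly on $\Omega_j\times[1/(4\sigma),1/\sigma]$. So (3.1) holds for $t\ge1/(2\sigma)$ and large $j$.

Let $\varphi$ be a scalar backward solution with $\varphi_0(x)=0$, and put $I(r)=E_r\varphi_r^2$. It suffices to show that, for large $j$, all $x\in\Omega_j$ and all $t\le1/\sigma$,
$$0<I(t)\le2^{1+\sigma}I(t/2)\quad\Longrightarrow\quad I(t/2)\le2^{1+\sigma}I(t/4).$$

Take a sequence of counterexamples, rescaled so that $t=I(1)=1$. By Lemma 3.1, a subsequence converges at times $r<1$ to a solution on $\mathbb R^n$. The same lemma gives the domination needed for $I(r)$ and the semigroup law to pass to the limit.

By Hermite expansion, the limit has $I(r)=\sum_{k\ge1}b_kr^k$ with $b_k\ge0$. It satisfies
$$\sum b_k\le1\le2^{1+\sigma}I(1/2),\qquad 2^{1+\sigma}I(1/4)\le I(1/2).$$
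Hence $\sum b_k2^{-k}(2^{k-1-\sigma}+2^{1+\sigma-k}-2)\le0$. Every bracket is positive, so $I\equiv0$. This contradicts $I(1/2)>0$.

For the last assertion, take uniformly Lipschitz approximations of the Euclidean coordinates as terminal values. ∎

Until the end of Section 7, $u$ is $\sigma$-admissible, $x\in\Omega$ and $0<t\le1$. We assume $\sigma\le\sigma_0(n)$ and decrease $\sigma_0$ finitely many times. For vectors $\xi$ and covectors $c$, set
$$\|\xi\|_t=(\xi^TG^{-1}\xi)^{1/2},\qquad\|c\|_t^*=(cGc^T)^{1/2},\qquad G=G(x,t).$$

**Lemma 3.3.** The following hold.

- (a) $\|a\|_t+\sqrt t\,\|\nabla a\|_t+t\|\Delta a\|_t\le Ce^{\eta\rho^2}$.
- (b) $(1-\eta)G\le t\partial_tG\le(1+\eta)G$.
- (c) If $\varphi,|\nabla\varphi|\in L^2_t$, $E\varphi=0$ and $E[\varphi a]=0$, then $tE|\nabla\varphi|^2\ge(1-\eta)E\varphi^2$.
- (d) If $y\in X$ and $d(x,y)^2=t$, then $\frac12\le\|u_0(y)-u_0(x)\|_t\le1$.

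*Proof.* For (a), use (3.1) and apply Lemma 3.1 between times $t$ and $64t$.

For the rest, consider a *blow-up sequence*: take $\sigma_j\to0$ and arbitrary $x_j\in\Omega_j$, $t_j\le1$. Rescale so that $t_j=1$. Compose $u^j$ with an affine map so that $u_0^j(x_j)=0$ and $G_j(x_j,1)=2I$.

By Lemma 3.1 and (3.1), a subsequence converges to a solution on $\mathbb R^n\times[0,\infty)$ with $G(1)=2I$ and $G(2^k)\le2^{k+1}I$ for $k\ge0$. Its Hermite expansion therefore contains only linear terms. After an orthogonal change of coordinates, it is the identity map.

This proves (d), since the limiting value is $1/\sqrt2$. It also proves (b), since $G_j(r)\to2rI$ and the $G_j''$ are locally bounded.

Suppose (c) fails for functions $\varphi_j$ with $E\varphi_j^2=1$. The logarithmic Sobolev inequality makes $\varphi_j^2$ uniformly integrable, so no $L^2$ mass escapes to infinity. By (R6), a limit $\varphi$ has norm one, is orthogonal to affine functions, and satisfies $E|\nabla\varphi|^2\le1-\eta$. For the Gaussian of covariance $2I$, such a function has $E|\nabla\varphi|^2\ge1$. This is a contradiction. ∎

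Integrating (b) gives
$$(t/r)^{1-\eta}G(r)\le G(t)\le(t/r)^{1+\eta}G(r)\qquad(r\le t).\tag{3.2}$$
Together with (d), this gives, for $d=d(x,y)\le\sqrt t$,
$$\tfrac12(d^2/t)^{(1+\eta)/2}\le\|u_0(y)-u_0(x)\|_t\le(d^2/t)^{(1-\eta)/2}.\tag{3.3}$$

Thus $u_0$ is injective on the topological manifold $\Omega$. By invariance of domain it is a chart. **We identify $\Omega$ with the open set $u_0(\Omega)\subset\mathbb R^n$.** The symbol $\partial_\xi$ denotes differentiation of the base point in these coordinates.

## 4. Differentiating the base point

Write $\varphi^\perp$ for the component of $\varphi\in L^2_t$ orthogonal to $1,a^1,\dots,a^n$. Put $\psi=2tD_ta$. By (2.1), $E\psi=0$ and $E[\psi a^T]=t\partial_tG$. Hence
$$\psi=\Lambda a+\psi^\perp,\qquad\Lambda=t(\partial_tG)G^{-1}.\tag{4.1}$$
Define
$$\alpha(t)=\big(E\|\psi^\perp\|_t^2\big)^{1/2},\qquad\tilde\alpha(t)=\int_0^t(r/t)^{2/5}\alpha(r)\frac{dr}r .$$
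Both are bounded by $C$, by Lemma 3.3(a) and (R2).

**Lemma 4.1.** Let $\varphi$ be a backward solution on $[0,t]$. Then $\varphi_0$ is $C^1$ on $\Omega$. Put $c_0=\partial\varphi_0(x)$ and $h_r=\varphi_r-\varphi_0(x)-c_0a_r$. For $r\le t$ and for $y\in X$ with $d(x,y)^2\le t$,
$$\|c_0\|_t^*\le C\|\varphi_t\|_{L^2_t},\qquad\|h_r\|_{L^2_r}\le C(r/t)^{1-\eta}\|\varphi_t\|_{L^2_t},\tag{4.2}$$
$$|h_0(y)|\le C\big(d(x,y)^2/t\big)^{1-\eta}\|\varphi_t\|_{L^2_t}.\tag{4.3}$$
If $\varphi_t=\varphi_t^\perp$, then $\|c_0\|_t^*\le\tilde\alpha(t)\|\varphi_t\|_{L^2_t}$.

*Proof.* For $r>0$, write $\varphi_r=\varphi_0(x)+c_ra_r+\varphi_r^\perp$. By (2.1), orthogonality and Lemma 3.3(c),
$$\frac d{dr}E_r(\varphi_r^\perp)^2=2E_r|\nabla\varphi_r^\perp|^2\ge\frac{2(1-\eta)}rE_r(\varphi_r^\perp)^2 .$$
So $r^{\eta-1}\|\varphi_r^\perp\|_{L^2_r}$ is nondecreasing.

Differentiating $E_r[\varphi_r^\perp a^T]=0$ gives $rc_r'G=E_r[\varphi_r^\perp(\psi^\perp)^T]$. Therefore $\|rc_r'\|_r^*\le\alpha(r)\|\varphi_r^\perp\|_{L^2_r}$.

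Now use (3.2) and $1-\eta-\frac{1+\eta}2>\frac25$. It follows that $c_r$ has a limit $c_0$ as $r\to0$, and
$$\|c_r-c_0\|_r^*\le\tilde\alpha(r)\|\varphi_r^\perp\|_{L^2_r}.$$
This proves (4.2) and the last assertion. Applying Lemma 3.1 to $h$ between times $0$ and $d(x,y)^2$ gives (4.3).

By (3.3) and (4.3), $c_0$ is the differential of $\varphi_0$ at $x$. It is continuous in $x$, because it is the locally uniform limit of the continuous functions $c_r$. ∎

**Lemma 4.2.** The kernel $p_t(x,y)$ and its time derivatives are $C^1$ in $x\in\Omega$. For all $k\ge0$ and $\beta>0$,
$$t^k|\partial_t^k\partial_\xi p|+t^{k+\frac12}|\nabla\partial_t^k\partial_\xi p|\le C(n,k,\beta)\|\xi\|_t\,e^{\beta\rho^2}p .$$
If $d(x,x')^2\le c(\beta)t$, the first-order Taylor remainder of $p_t(x',\cdot)$ at $x$ obeys the same bound, with $(d(x,x')^2/t)^{1-\eta}$ in place of $\|\xi\|_t$.

*Proof.* Apply Lemma 4.1 on $[0,\vartheta t]$ with terminal value $(\partial_t^kp)_{(1-\vartheta)t}(\cdot,y)$. By (R2) and the triangle inequality, its $L^2_{\vartheta t}$ norm is at most
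$$C(n,k,\vartheta,\beta')\,t^{-k-n/2}\exp\Big(-\frac{(1-\beta')d(x,y)^2}{4(1+\vartheta)t}\Big).$$
For small $\vartheta$ and $\beta'$, this is at most $Ct^{-k}e^{\beta\rho^2}p$. For the gradient bounds, apply the same argument to difference quotients in $y$. ∎

These bounds allow us to differentiate in $x$ under the integrals below. Define $s=s_\xi=\partial_\xi\log p$. Then $\partial_\xi P_t\varphi=E[s\varphi]$. In particular,
$$Es=0,\qquad E[sa]=\xi,\qquad s=\xi^TG^{-1}a+s^\perp,\qquad\|s^\perp\|_{L^2_t}\le\tilde\alpha(t)\|\xi\|_t.\tag{4.4}$$
The last inequality is Lemma 4.1 with terminal value $s^\perp$.

## 5. Entropy estimates

Define
$$q=\frac n2-t\Delta f,\qquad w=f+t\partial_tf,\qquad v=w-q=f+2t\partial_tf+t|\nabla f|^2-\frac n2 .$$
On $\Omega\times(0,1]$, put
$$U=E[wa],\qquad V=E[va],\qquad N=t^{-n/4}\!\int p^{1/2}dm,\qquad Q=\kappa t+t^{-n/4}\!\int|q|\,p^{1/2}dm .$$
The function $N$ is the exponential of a normalized Rényi entropy. Let $N_0$ be its value on $\mathbb R^n$, and set
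$$\mathcal D=\kappa+\operatorname*{osc}_{\Omega\times(0,1]}N .$$
The exponent $\frac12$ lets us absorb growing weights. Indeed, (R2) gives
$$E\big[|q|e^{\rho^2/11}\big]\le CQ,\qquad Q\le C.\tag{5.1}$$

**Lemma 5.1.**

(a) We have $Q\le-2t\partial_tN+C\kappa t$. Hence $\int_0^1Q(x,t)\,dt/t\le C\mathcal D$.

(b) If $h$ is a backward solution with $h_0(x)=0$, then
$$E_t[wh_t]=-\int_0^tE_r[qh_r]\frac{dr}r .$$
Consequently $V-U=t\partial_tU$, $\ \|V-U\|_t\le CQ$, and $\|U\|_t\le C\mathcal D$.

(c) The functions $G,N,U,V$ are $C^1$, and $\pm\partial_\xi G\le C\|\xi\|_tG$. The first-order Taylor remainders in $x$ of $N,U,V$ are $O((d^2/t)^{1-\eta})$, with vectors measured in $\|\cdot\|_t$.

(d) The quantity $\iota=\mathcal D+\sup(\|\partial N\|_t^*+\|\partial U\|_t)$ tends to $0$ as $\sigma\to0$, uniformly over admissible solutions. Here $\|\partial U\|_t$ is the operator norm.

*Proof.* (a) For $0<\theta<1$, integration by parts gives
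$$\int p^\theta\Delta f=\theta\int p^\theta|\nabla f|^2,\qquad\frac d{dt}\int p^\theta=(1-\theta)\int p^\theta\Delta f.\tag{5.2}$$
Hence $-2t\partial_tN=t^{-n/4}\int qp^{1/2}$. By (R2) and (R3),
$$q\ge-C\kappa t\,e^{\eta\rho^2}.\tag{5.3}$$
Together these give (a).

(b) We have $wp=-p\log p-t\partial_tp$, so $(\partial_t-\Delta)(wp)=p\Delta f$. Since $E_rh_r=0$, this gives
$$\frac d{dr}E_r[wh_r]=-\frac1rE_r[qh_r].$$
The boundary term at $r=0$ vanishes, because $w-\frac n2\log r$ is bounded in $L^2_r$ and $\|h_r\|_{L^2_r}=O(\sqrt r)$. For the consequences, take $h=a$ and use (5.1), (3.2) and (a).

(c) We have $\partial_\xi G=E[s\,aa^T]$, which gives the bound on $\partial_\xi G$. For the remaining assertions, Taylor-expand the integrands using Lemma 4.2, Lemma 3.3(a) and (3.3). The nonlinear terms are controlled because $p_t(x',\cdot)/p_t(x,\cdot)$ and its reciprocal are at most $C_\beta e^{\beta\rho^2}$ when $d(x,x')^2\le t$. The constant $\frac n2\log t$ in $f$ contributes nothing, since $Ea=0$.

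(d) On $\mathbb R^n$ we have $N\equiv N_0$ and $U\equiv0$. So along any blow-up sequence, $N(\cdot,1)\to N_0$ and $U(\cdot,1)\to0$ locally uniformly. By (c), any limit $c$ of their differentials at $x_j$ satisfies $|cy|\le C|y|^{2-2\eta}$ for small $y$. Thus $c=0$. ∎

Put $k(\lambda)=\min(\lambda^{3/4},\lambda^{-1/3})$ and
$$\mathcal E(x,t)=t^{1/3}+\int_0^1k(r/t)\,Q(x,r)\frac{dr}r .$$
By Lemma 5.1(a), $\mathcal E\le t^{1/3}+C\mathcal D$.

**Lemma 5.2.** $\alpha^2+\tilde\alpha^2\le C\mathcal E$.

*Proof.* Let $\Sigma=t\nabla^2f-\frac12g$, where $g$ is the metric tensor of $X$. Put
$$H=t^{-n/8}\int|\Sigma|^2p^{3/4},\qquad J=t^{-n/8}\int q\,p^{3/4}.$$
By (R2) and (5.3), $|J|\le CQ$ and $J\ge-C\kappa t$.

*Step 1: $H\le\frac12tJ'+CQ$.* Write $\theta=\frac34$, $A=t\Delta f$ and $B=t|\nabla f|^2$. Put $I_0=\int p^\theta$ and $I_1=\int p^\theta A=\theta\int p^\theta B$. By (5.2), $tI_0'=(1-\theta)I_1$.

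Testing the Bochner inequality against $p^\theta$ gives
$$t^2\int p^\theta|\nabla^2f|^2\le\int p^\theta(A-\theta B)\big(A-\tfrac\theta2B\big)+\kappa t\int p^\theta B .$$
Differentiating $I_1=\theta\int p^\theta B$, using $t\partial_tf=A-B$, gives
$$tI_1'=I_1-2\theta\int p^\theta(A-B)\big(A-\tfrac\theta2B\big).$$
Now use the identities
$$A-\theta B=\theta(A-B)+(1-\theta)\big(\tfrac n2-q\big),\qquad|\Sigma|^2=t^2|\nabla^2f|^2-A+\tfrac n4 .$$
With $J_0=\int p^\theta q=\frac n2I_0-I_1$, we obtain
$$\int p^\theta|\Sigma|^2\le\tfrac12(J_0+tJ_0')-(1-\theta)\int p^\theta q\big(A-\tfrac\theta2B\big)+\kappa t\int p^\theta B .$$
Since $|A|+B\le Ce^{\eta\rho^2}$, multiplying by $t^{-n/8}$ proves Step 1.

*Step 2: an equation for $\psi$.* Let $\chi$ be a time-independent, compactly supported function as in (R5). Differentiate $E[\chi\psi]=2tE\langle\nabla\chi,\nabla a\rangle$ in time, using (2.1) and
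$$D_t\langle\nabla\chi,\nabla a\rangle=\langle\nabla D_t\chi,\nabla a\rangle+\langle\nabla\chi,\nabla D_ta\rangle-2\nabla^2f(\nabla\chi,\nabla a).$$
The terms containing $D_t\chi$ cancel, leaving
$$E[\chi D_t\psi]=E\langle\nabla\chi,\nabla\psi\rangle-4E\,\Sigma(\nabla\chi,\nabla a).\tag{5.4}$$
By density and cutoff, we may take $\chi$ to be a component of $\psi^\perp$ at the given time.

*Step 3: integration in time.* Fix a covector $\ell$ and put $b(t)=E(\ell\psi^\perp)^2$. We have $D_t\psi^\perp=D_t\psi-\Lambda D_ta-\Lambda'a$. So (5.4), (2.1) and orthogonality give
$$tb'=2tE|\nabla\ell\psi^\perp|^2-8tE\,\Sigma(\nabla\ell\psi^\perp,\nabla\ell a).$$
By Young's inequality and Lemma 3.3(a),(c),
$$tb'\ge\tfrac32b-C(\ell G\ell^T)H .$$
Integrate from $t$ to $1$, use (3.2) and $\alpha(1)\le C$, and sum over a $\|\cdot\|_t^*$-orthonormal basis of covectors. This gives
$$\alpha(t)^2\le Ct^{1/3}+C\int_t^1(t/r)^{1/3}H(r)\frac{dr}r .$$
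Insert Step 1 and integrate by parts. The boundary terms satisfy $t^{1/3}J(1)-J(t)\le Ct^{1/3}$. Hence
$$\alpha(t)^2\le Ct^{1/3}+C\int_t^1(t/r)^{1/3}Q(r)\frac{dr}r .$$
Finally, Cauchy–Schwarz gives $\tilde\alpha(t)^2\le C\int_0^t(r/t)^{3/4}\alpha(r)^2\,dr/r$. Fubini's theorem finishes the proof. ∎

## 6. An almost isometric flow

**Proposition 6.1.** With covariance taken with respect to $E$,
$$\partial_\xi V=(\Lambda-I)\xi+E[s^\perp\psi^\perp]+\mathrm{Cov}(v,sa).\tag{6.1}$$
Moreover,
$$\|\partial_\xi V-(\Lambda-I)\xi\|_t\le C(\mathcal E+Q+\|U\|_t)\|\xi\|_t.\tag{6.2}$$

*Proof.* Since $\partial_\xi a=-\xi=-E[sa]$, differentiating $V=E[va]$ gives
$$\partial_\xi V=E[(\partial_\xi v)a]+\mathrm{Cov}(v,sa).$$
Since $\partial_\xi f=-s$, the formula for $v$ gives
$$\partial_\xi v=-s-2tD_ts .$$
Differentiating $E[sa]=\xi$ in time gives $2tE[(D_ts)a]=-E[s\psi]$. Thus $E[(\partial_\xi v)a]=-\xi+E[s\psi]$, and (4.1) yields (6.1).

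Now let $\|\xi\|_t=1$. By (4.4) and Lemma 5.2,
$$\|E[s^\perp\psi^\perp]\|_t\le\tilde\alpha\alpha\le C\mathcal E .$$
For the covariance term, take $\|\ell\|_t^*=1$ and let $\varphi$ be the backward solution on $[0,t]$ with $\varphi_t=s\,\ell a$. Then $|\varphi_t|\le Ce^{2\eta\rho^2}$, so $|\mathrm{Cov}(q,\varphi_t)|\le CQ$ by (5.1).

Take $c_0$ and $h$ from Lemma 4.1. By Lemma 5.1(b),
$$\mathrm{Cov}(w,\varphi_t)=c_0U-\int_0^tE_r[qh_r]\frac{dr}r .$$
We claim that
$$|h_r(y)|\le C(r/t)^{1-\eta}e^{d(x,y)^2/(11r)}\qquad(0<r\le t).$$
For $r\le t/2$, use (4.2) and apply Lemma 3.1 between times $r$ and $2r$. For $r\ge t/2$, use $|h_t|\le Ce^{2\eta\rho^2}$ and (R2).

Therefore (5.1) gives
$$|\mathrm{Cov}(w,\varphi_t)|\le C\|U\|_t+C\int_0^t(r/t)^{1-\eta}Q(r)\frac{dr}r\le C(\|U\|_t+\mathcal E).$$
Since $v=w-q$, this proves (6.2). ∎

On $\Omega$, consider the Riemannian metrics and the differential equation
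$$g_t=2t\,G(\cdot,t)^{-1},\qquad \dot z=\frac{V(z,t)}{2t}.\tag{6.3}$$
Let $\Phi_{\tau,T}$ be its $C^1$ flow from time $\tau$ to time $T$, where defined.

**Proposition 6.2.** Along any solution $z:[\tau,T]\to\Omega$ with $0<\tau<T\le1$, and for every $\xi\neq0$,
$$\Big|\log\frac{|d\Phi_{\tau,T}\,\xi|_{g_T}}{|\xi|_{g_\tau}}\Big|\le C(\mathcal D+T^{1/3}).$$

*Proof.* All quantities are evaluated at $(z(t),t)$. We first show that the errors in (6.2) remain summable although the base point moves.

Put $y(t)=\|U\|_t$, so that $\|V\|_t\le y+CQ$. Lemmas 3.3(b) and 5.1 give, for almost every $t$,
$$ty'\le-\tfrac{1-\eta}2y+CQ+C\iota\|V\|_t\le-\tfrac14y+CQ,$$
provided $\sigma_0$ is small. Since $y(\tau)\le C\mathcal D$, it follows that
$$\int_\tau^T(y+\|V\|_t)\frac{dt}t\le C\mathcal D+C\int_\tau^TQ\frac{dt}t .$$
On the other hand, $2t\frac d{dt}N(z(t),t)=2t\partial_tN+\partial_VN$. So Lemma 5.1(a) gives
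$$\int_\tau^TQ\frac{dt}t\le C\mathcal D+\iota\int_\tau^T\|V\|_t\frac{dt}t .$$
For small $\iota$, these two inequalities imply
$$\int_\tau^T(Q+\|U\|_t+\|V\|_t)\frac{dt}t\le C\mathcal D.\tag{6.4}$$

Next fix $\lambda>0$ and differentiate $N(z(t),\lambda t)$ in the same way. By (3.2) and (6.4),
$$\int_{[\tau,T]\cap(0,1/\lambda]}Q(z(t),\lambda t)\frac{dt}t\le C\mathcal D\max\big(1,\lambda^{-(1+\eta)/2}\big).$$
The right side is integrable against $k(\lambda)\,d\lambda/\lambda$, because $\frac34>\frac{1+\eta}2$. Hence
$$\int_\tau^T\mathcal E\frac{dt}t\le C(\mathcal D+T^{1/3}).\tag{6.5}$$

Finally, let $\xi(t)$ solve the linearized equation $2t\dot\xi=\partial_\xi V$. Since $t\partial_t(G^{-1})=-G^{-1}\Lambda$,
$$t\frac d{dt}\log g_t(\xi,\xi)=\frac{\xi^TG^{-1}\big(\partial_\xi V-(\Lambda-I)\xi\big)}{\|\xi\|_t^2}+O(\|V\|_t).$$
The last term comes from $\partial_VG$. Integrate, and use (6.2), (6.4) and (6.5). ∎

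## 7. The chart

Let $d_t$ be the length distance of $(\Omega,g_t)$.

**Lemma 7.1.**

- (a) The $g_t$-length of a curve in $\Omega$ is at most $e^{\kappa t}$ times its $d$-length.
- (b) On $\Omega$ we have $d\le e^{C(\mathcal D+t^{1/3})}d_t+C\sqrt t$.
- (c) Solutions of (6.3) satisfy $d(z(\tau),z(t))\le C\sqrt t$ for $\tau\le t$.

*Proof.* (a) For every covector $\ell$, (R4) gives, almost everywhere,
$$\ell G\ell^T=2\int_0^tP_r|\nabla\ell u_r|^2dr\ge2te^{-2\kappa t}|\nabla\ell u_0|^2.$$
Since $G$ is continuous, the Sobolev-to-Lipschitz property turns this into a bound on the local Lipschitz constant of $\ell u_0$ at every point. This proves (a).

(b) Let $h$ be $1$-Lipschitz on $X$. By (4.4) and the Poincaré inequality in (R4),
$$|\partial_\xi P_th|=|E[sh]|\le(1+\tilde\alpha^2)^{1/2}e^{\kappa t}|\xi|_{g_t}.$$
Lemma 5.2 gives $\tilde\alpha^2\le C(\mathcal D+t^{1/3})$, and (R2) gives $|P_th-h|\le C\sqrt t$. Integrate along curves, taking $h$ to be a distance function.

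(c) For such $h$ we also have $|\partial_tP_th|\le Ct^{-1/2}$. Since $\|V\|_t\le C$, it follows that $|\frac d{dt}P_th(z(t))|\le Ct^{-1/2}$. Integrate with $h=d(z(\tau),\cdot)$. ∎

**Theorem 7.2.** There is $c_n>0$ such that the following holds for $T,\lambda\in(0,c_n]$. The limit $F_T=\lim_{\tau\to0}\Phi_{\tau,T}$ exists on $B_{1/100}(o)$. With $z_0=F_T(o)$, the map
$$\mathcal F_T=g_T(z_0)^{1/2}(F_T-z_0)$$
is a chart on $B_{\lambda\sqrt T}(o)$ of distortion at most $C(\mathcal D+T^{1/3}+\lambda)$.

*Proof.* Let $L=C(\mathcal D+T^{1/3})$ dominate the bound in Proposition 6.2 and the exponent in Lemma 7.1(b). We may assume $L\le1/10$. By Lemma 7.1(c), a solution that meets $B_{1/3}(o)$ at a time in $(0,T]$ stays in a compact subset of $\Omega$. So it exists on all of $(0,T]$.

*Upper bound.* Apply the flow to a minimizing geodesic. Proposition 6.2 and Lemma 7.1(a) give
$$d_T(\Phi_{\tau,T}x,\Phi_{\tau,T}y)\le e^{L+\kappa\tau}d(x,y)\qquad(x,y\in B_{1/6}(o)).$$
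For $\tau'<\tau$, take $y=\Phi_{\tau',\tau}x$. Then $d(x,y)\le C\sqrt\tau$, so the limit $F_T$ exists.

*Lower bound.* Let $x,y\in B_{1/100}(o)$. An almost $d_T$-minimizing curve between $\Phi_{\tau,T}x$ and $\Phi_{\tau,T}y$ lies in $B_{1/3}(o)$, by Lemma 7.1(b). Flow it back to time $\tau$ and apply Lemma 7.1(b) again. This gives
$$d(x,y)\le e^{2L}d_T(\Phi_{\tau,T}x,\Phi_{\tau,T}y)+C\sqrt\tau .$$
Letting $\tau\to0$ shows that $F_T$ has distortion at most $2L$ as a map into $(\Omega,d_T)$.

*Freezing the metric.* The $d_T$-ball of radius $20\lambda\sqrt T$ about $z_0$ is relatively compact in $\Omega$, by Lemma 7.1(b). On this ball, Lemma 5.1(c) gives
$$e^{-C\lambda}g_T(z_0)\le g_T\le e^{C\lambda}g_T(z_0).$$
So on the concentric ball of radius $2\lambda\sqrt T$, the distance $d_T$ agrees with the Euclidean distance of $g_T(z_0)$ up to a factor $e^{C\lambda}$. This proves the distortion bound. The image is open by invariance of domain. ∎

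Choose $T$ and $\lambda$ small, then apply Lemmas 5.1(d) and 3.2 and rescale. We obtain the following.

**Corollary 7.3.** For every $\varepsilon>0$ there is $\sigma'(n,\varepsilon)>0$ such that, if $o$ is $\sigma'$-flat, then $B_{1000}(o)$ has a chart of distortion at most $\varepsilon$.

## 8. The linear estimates

We first bound $\mathcal D$ by the volume deficit. By Lemma 5.1(a), $N-C\kappa t$ is nonincreasing in $t$. At points of density one, $N\to N_0$ as $t\to0$. These points are dense, so $N\le N_0+C\kappa t$ on $\Omega$.

On a cone with volume ratio $\theta$, the heat kernel from the tip is $\theta^{-1}(4\pi t)^{-n/2}e^{-d^2/4t}$. So $N=\sqrt\theta N_0$ at the tip. By monotonicity and blowing down, an $\mathrm{RCD}(0,n)$ space with asymptotic volume ratio $\theta>0$ satisfies
$$\sqrt\theta\,N_0\le N(x,t)\le N_0\qquad\text{for all }x,t.\tag{8.1}$$

**Proof of Theorem B.** If $\delta_n$ is small, Lemma 3.2 provides a $\sigma_0$-admissible solution centred at $o$ in every rescaling of $X$. By (8.1), $\mathcal D\le C\delta$.

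Theorem 7.2 therefore gives charts on $B_j(o)$ that send $o$ to $0$ and have distortion at most $C\delta+1/j$. A subsequence converges to a map $X\to\mathbb R^n$ of distortion at most $C\delta$. Its image is closed by completeness and open by invariance of domain, so it is onto. ∎

**Proof of Theorem C(2).** Take rescalings converging to a tangent cone at $o$. They eventually carry $\sigma_0$-admissible solutions centred at $o$. Apply (8.1) to the cone. Convergence of $N(\cdot,1)$ and monotonicity then give $\mathcal D\le C(1-\Theta(o))+o(1)$. Now apply Theorem 7.2 with $T$ and $\lambda$ small. ∎

**Proof of Theorem A, apart from smoothing.** The cone $X=C(M)$, with tip $o$ and radial coordinate $R$, is a noncollapsed $\mathrm{RCD}(0,n+1)$ space [Ke, DG]. Its volume ratio is $1-\delta$. We apply the preceding sections in dimension $n+1$.

*The coordinates.* Let $\phi_1,\dots,\phi_{n+1}$ be orthogonal eigenfunctions on $M$ for the first $n+1$ positive eigenvalues, each with mean square $1/(n+1)$. Write the eigenvalues as $\gamma_i(\gamma_i+n-1)$ with $\gamma_i>0$, and set
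$$u=(R^{\gamma_1}\phi_1,\dots,R^{\gamma_{n+1}}\phi_{n+1}).$$
This map is harmonic with polynomial growth, so it is a time-independent backward solution.

As $\delta\to0$, we have $X\to\mathbb R^{n+1}$ and $M\to S^n$. By (R6), $u$ converges to the identity up to orthogonal transformations. So for $\delta\le\delta_n$, Lemma 3.2 shows that $u$ is $\sigma_0$-admissible. Also, the next eigenvalue of $M$ is strictly larger. By (8.1), $\mathcal D\le C\delta$.

*Scaling.* In the coordinates $u$, dilation by $b>0$ is the linear map $S_b=\mathrm{diag}(b^{\gamma_i})$. We have
$$V(S_bx,b^2t)=S_bV(x,t),\qquad G(S_bx,b^2t)=S_bG(x,t)S_b .$$
Hence the coordinates, the flow and $\mathcal F_T$ extend to all of $X$ and all $T>0$.

When the base point is $o$, the function $v$ is constant in space and $\psi=R\partial_Ru$. Thus $V(o,t)=0$, $\psi^\perp=0$ and $\Lambda=\Lambda_0:=\mathrm{diag}(\gamma_i)$. By (6.1),
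$$\partial V(o,t)=\Lambda_0-I .$$
Also $g_T(o)^{1/2}=\mathrm{diag}(c_iT^{(1-\gamma_i)/2})$ for some constants $c_i>0$. It follows that $F_T(o)=o$ and
$$\mathcal F_{b^2T}(S_bx)=b\,\mathcal F_T(x).\tag{8.2}$$
Scaling removes the term $T^{1/3}$ from Theorem 7.2. So for every $T$, the map $\mathcal F_T$ has distortion at most $C(\delta+\lambda)$ on $B_{\lambda\sqrt T}(o)$.

*The limit $T\to\infty$.* Fix $x$ and put $z=F_T(x)$. Then
$$2T\partial_T\mathcal F_T(x)=g_T(o)^{1/2}\big(V(z,T)-(\Lambda_0-I)z\big).$$
With norms based at $o$, we have $\|z\|_T=|\mathcal F_T(x)|/\sqrt{2T}=O(T^{-1/2})$. By Lemma 5.1(c), Lemma 3.3(d) and (3.2), the right side above is
$$O\big(\sqrt T\,\|z\|_T^{3/2}\big)=O(T^{-1/4}).$$
Hence $\mathcal F=\lim_{T\to\infty}\mathcal F_T$ exists. It has distortion at most $C\delta$, and it is onto $\mathbb R^{n+1}$ as in the proof of Theorem B. By (8.2), it is homogeneous of degree one.

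*Restriction to $M$.* On $M=\{R=1\}$, set $\Psi=\mathcal F/|\mathcal F|$. Since $\mathcal F$ maps rays bijectively to rays, $\Psi$ is a homeomorphism onto $S^n$.

The distance from $x\in M$ to the ray through $y\in M$ is $\sin\min(d_M(x,y),\frac\pi2)$. Since also $|\log|\mathcal F(x)||\le C\delta$, we get
$$e^{-2C\delta}\le\frac{\sin\min(d_{S^n}(\Psi x,\Psi y),\frac\pi2)}{\sin\min(d_M(x,y),\frac\pi2)}\le e^{2C\delta}.$$
This bounds the local Lipschitz constants of $\Psi$ and $\Psi^{-1}$ by $e^{2C\delta}$. Both spaces are length spaces, so $\Psi$ has distortion at most $2C\delta$.

The only choice made was the eigenbasis. Changing it multiplies $u$, and hence $\Psi$, by an orthogonal matrix. ∎

## 9. Gluing and smoothing

We use John's approximation theorem [Jo].

**(J)** If a map from a ball of radius $r$ in $\mathbb R^n$ into $\mathbb R^n$ changes distances by at most $\varepsilon r$, with $\varepsilon\le1$, then it is within $C\varepsilon r$ of an isometry.

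**Proposition 9.1.** Let $X,Y$ be proper length spaces, let $\mathcal K\subset X$, and let $\varepsilon\le\varepsilon(n)$. Suppose $\pi:B_{1000}(\mathcal K)\to Y$ changes distances by at most $\varepsilon$. Suppose that for all $x\in\mathcal K$, both $B_{1000}(x)$ and $B_{1000}(\pi x)$ have charts of distortion at most $\varepsilon$. Then there is $F:B_1(\mathcal K)\to Y$ of distortion at most $C\varepsilon$ with $d(F,\pi)\le C\varepsilon$.

*Proof.* Choose a maximal $1$-separated set $\{x_i\}\subset\mathcal K$. By volume counting in the charts, it can be coloured with $k=k(n)$ colours so that points of the same colour are at least $100$ apart.

Normalize each chart to send its centre to $0$. By openness and properness, its image contains $B_{500}(0)$. Applying (J) to $\pi$ in these charts gives maps $\varphi_i:B_{100}(x_i)\to Y$. They have distortion at most $2\varepsilon$, are $C\varepsilon$-close to $\pi$, and have images containing $B_{50}(\pi x_i)$.

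Let $\mathcal K_l$ be the set of centres of the first $l$ colours, and let $r_l=3-l/k$. Starting from the empty map, we construct $F_l:B_{r_l}(\mathcal K_l)\to Y$ with distortion and distance from $\pi$ at most $C_l\varepsilon$.

Let $x_i$ have colour $l+1$, and work in its chart. On $B_{r_l}(\mathcal K_l)\cap B_{20}(x_i)$, the map $h=\varphi_i^{-1}F_l$ has distortion at most $C\varepsilon$ and is $C\varepsilon$-close to the identity. Put $c=1/(100k)$ and choose:

- a smooth function $0\le\varrho\le c$ with $|\nabla\varrho|\le c$, equal to $c$ for $|z|\le6$ and to $0$ for $|z|\ge8$;
- a cutoff $\chi$, equal to $1$ for $|z|\le4$ and to $0$ for $|z|\ge5$;
- a radial mollifier $\zeta$ supported in the unit ball.

Set
$$\tilde h(z)=\chi(z)z+(1-\chi(z))\int h(z+\varrho(z)y)\zeta(y)\,dy .$$
This is defined on $B_{r_{l+1}}(\mathcal K_{l+1})\cap B_{15}(x_i)$. Let $F_{l+1}=\varphi_i\tilde h$ on these disjoint sets, and let $F_{l+1}=F_l$ elsewhere.

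The new map is $C\varepsilon$-close to $\pi$. This gives the distortion bound for pairs at distance at least $c/2$. For a closer pair, there is nothing to prove if both points are unmodified or both lie in $\{|z|<4\}$. In the remaining case, both lie in $B_{r_{l+1}}(\mathcal K_l)\cap B_{15}(x_i)$.

Let $z$ be a point of this set with $\varrho(z)>0$. By (J), there is an isometry $A_z$ with $|h-A_z|\le C\varepsilon\varrho(z)$ on $B_{4\varrho(z)}(z)$. When $\varrho(z)\ge c/2$, we take $A_z=\mathrm{id}$. The averaging reproduces affine maps, so differentiating its kernel gives
$$|\tilde h-h|\le C\varepsilon\varrho(z),\qquad|D\tilde h-DA_z|\le C\varepsilon\qquad\text{on }B_{\varrho(z)}(z).$$
If $|z-z'|<\max(\varrho(z),\varrho(z'))$, the second estimate bounds the distortion of the pair. Otherwise the first estimate does. This completes the induction, and we take $F=F_k$. ∎

**Proof of Theorem C(1) and the first part of Theorem D.** Multiply all distances by a large factor depending on $n$ and $\varepsilon$, and then take $\delta$ small.

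For Theorem C(1), let $\mathcal K$ be the original unit ball, let $Y=\mathbb R^n$, and take $\pi$ from (R1). For Theorem D, let $\mathcal K=X$. In both cases, volume continuity and Bishop–Gromov comparison make the points of $\mathcal K$ and $Y$ as flat as we wish.

Apply Corollary 7.3 and Proposition 9.1 with $\varepsilon/C$ in place of $\varepsilon$. The resulting map is open by invariance of domain. In Theorem D its image is also closed, so it is onto. ∎

**Lemma 9.2.** Let $F:M\to Y$ be a homeomorphism of closed Riemannian $n$-manifolds with distortion at most $\varepsilon$, where $0<\varepsilon\le\varepsilon(n)$. Then $F$ is a uniform limit of diffeomorphisms of distortion at most $C\varepsilon$.

*Proof.* Embed $Y$ isometrically in a Euclidean space, with nearest-point projection $\Pi$. Put $F^\tau=\Pi\circ P_\tau F$. For small $\tau$ this is smooth, and it converges uniformly to $F$.

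Take any $x_j\in M$ and $\tau_j\to0$, and blow up at $x_j$ at scale $\sqrt{\tau_j}$. A subsequence of the rescaled maps $F$ converges to a map $F_\infty:\mathbb R^n\to\mathbb R^n$ of distortion at most $\varepsilon$. The differentials $dF^{\tau_j}(x_j)$ converge to $d(P_1F_\infty)(0)$.

Applying (J) on dyadic balls gives an isometry $A$ with $|F_\infty(y)-Ay|\le C\varepsilon(1+|y|)^2$. So the limiting differential is within $C\varepsilon$ of $O(n)$.

Thus, for small $\tau$, the differential $dF^\tau$ is everywhere within $2C\varepsilon$ of a linear isometry. In particular, $F^\tau$ is a covering map. It is homotopic to the homeomorphism $F$, so it is a diffeomorphism. The bound on its differential gives the distortion bound. ∎

Lemma 9.2 gives the diffeomorphism in Theorem A when $\delta>0$. When $\delta=0$, the map $\Psi$ is already an isometry.

For the second part of Theorem D, rescale $Y$ so that its unit balls are almost Euclidean and the curvature bound is small. The first part then gives homeomorphisms $M_j\to Y$ whose distortions tend to $0$. Lemma 9.2 replaces them by diffeomorphisms with the same property, and their inverses $\phi_j$ satisfy $\phi_j^*g_j\to g$ in $C^0$. This completes the proofs of Theorems A–D. ∎
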